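# The Laplacian is the critical magnetic diffusion for the forced two-dimensional inviscid MHD equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** The two-dimensional inviscid MHD equations with magnetic diffusion $(-\Delta)^\beta$ are known to be globally regular for $\beta>1$, and this remains true with smooth external forces. We prove that the exponent $1$ cannot be lowered. For every $\beta\in(\frac12,1)$ we construct a smooth periodic solution whose vorticity blows up in finite time, with forces that are $C^\infty$ in space and time through the singular time. The result also covers the directional diffusion of Dong, Li and Wu.

## 1. Introduction

On $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$ we consider

$$
\begin{aligned}
&\partial_tu+u\cdot\nabla u+\nabla\pi=b\cdot\nabla b+f_u,\\
&\partial_tb+u\cdot\nabla b+\mathcal Db=b\cdot\nabla u+f_b,\qquad \nabla\cdot u=\nabla\cdot b=0 .
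\end{aligned}\tag{1.1}
$$

Here $\mathcal D$ is a Fourier multiplier whose symbol $d\in C^3(\mathbb R^2\setminus\{0\})$ is positive, even in each variable and homogeneous of degree $2\beta$. The main example is $(-\Delta)^\beta$. Another is the directional diffusion $(|\partial_2|^{2\beta}b_1,|\partial_1|^{2\beta}b_2)$ of [13], composed with the Leray projection so that it preserves $\nabla\cdot b=0$. Its symbol is $(|\xi_1|^{2\beta+2}+|\xi_2|^{2\beta+2})/|\xi|^2$.

**Previous results.** The basic question is how much magnetic diffusion prevents singularities.

- Cao–Wu–Yuan [7] and Jiu–Zhao [16] proved global regularity for $\beta>1$. Dong–Li–Wu [13] treated directional diffusion in the same range.
- Agélas [1] and Ye [20] reduced the diffusion to the Laplacian times a logarithmic factor.
- For $\beta=1$, small periodic data give global solutions (Wei–Zhang [17]), and the vorticity equation is mildly ill-posed in $L^\infty$ (Wu–Zhao [18], following Elgindi–Masmoudi [15]). The large-data problem is open; see [19].

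To our knowledge, finite-time breakdown of a classical solution of (1.1) was not known for any $\beta$, with or without smooth forces. Related blowup results concern a one-dimensional model [10], or instantaneous blowup associated with non-uniqueness [9].

**Theorem 1.** *Let $\frac12<\beta<1$. There are $T<\infty$, divergence-free forces $f_u,f_b\in C^\infty(\mathbb R\times\mathbb T^2)$ supported in $0\le t\le T$, and a smooth solution of (1.1) on $[0,T)\times\mathbb T^2$ such that*

$$\lim_{t\uparrow T}\|\operatorname{curl}u(t)\|_{L^\infty}=\infty .$$

*Initially $b=0$ and $u$ is a shear flow given by a trigonometric polynomial. The forces can be made arbitrarily small in any prescribed $C^\nu$ norm.*

The following counterpart is an adaptation of [7, 13, 16]. We prove it in Section 7.

**Theorem 2.** *If $\beta>1$, all smooth divergence-free data and forces give a global smooth solution of (1.1).*

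Thus $\beta=1$ is the threshold for the smoothly forced problem. We do not settle the endpoint $\beta=1$, the range $\beta\le\frac12$, or blowup without forces.

**The mechanism.** At small scales a uniform field $\bar b(t)e_1$ damps the vorticity, with symbol $\bar b^2\xi_1^2/d(\xi)$. This damping has no maximum principle. To compete with a shear rate $\Omega$ at frequency $\lambda$, it suffices that $\bar b\sim\Omega^{1/2}\lambda^{\beta-1}$. If $\beta<1$ and $\Omega=\lambda^{o(1)}$, a smooth force can switch such a field on and off rapidly.

We apply this control to long waves on a shear flow containing a thin vorticity defect. For $\beta>\frac12$ the damping acts on a long wave only while its vertical frequency passes through zero. This lets us prescribe the vertical velocity of the wave. The wave grows from a negligible seed, changes the mean flow slightly, and is then destroyed. Many such steps produce a thinner copy of the defect and increase $\Omega$. We then iterate.

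Amplifying negligible seeds through infinitely many scales, and leaving the errors in a smooth force, is the strategy of Córdoba and Martínez-Zoroa [8], developed in [2, 3]. Frequency truncation is also used in [4]. Our amplification mechanism is different. It draws on Joule damping [11], the vorticity-defect approximation [5], and the Orr and echo effects (see [12]).

## 2. Shear flows and long waves

Until Section 7 we assume $\frac12<\beta<1$ and put $\kappa=(1-\beta)/2<\frac14$.

Identify $\mathbb T_\lambda=\mathbb R/2\pi\lambda\mathbb Z$ with $[-\pi\lambda,\pi\lambda]$, with Lebesgue measure. Write $\hat f(\xi)=\int fe^{-i\xi y}dy$. Let $d_\lambda\xi$ be $\lambda^{-1}$ times counting measure on $\lambda^{-1}\mathbb Z$. For real odd $f$, the function $f^\sharp=-i\hat f$ is real and odd. The norms $\|\cdot\|_p$ and the inner product $(\cdot,\cdot)$ refer to $d_\lambda\xi$ on $\xi>0$. We also use

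$$[f]_a=\frac1{2\pi}\int|\xi|^a|\hat f|\,d_\lambda\xi,\qquad \|f\|_{L^\infty}\le[f]_0,\qquad |f(y)-f(0)|\le2|y|^\kappa[f]_\kappa .$$

Our background solutions are the steady shear flows

$$u=\Omega\lambda^{-1}U(\lambda x_2)e_1,\quad b=0,\qquad U''=\alpha q,\quad g=q^\sharp, \tag{2.1}$$

where $U$ is odd and $0<\alpha\le1$. Thus $\widehat{U'}=\alpha g/\xi$.

A constant $K\ge1$ is fixed in Section 3. We assume $\alpha\lambda\ge2K$ and set $k=\lambda^{-1}\lceil\alpha\lambda/(2K)\rceil$. Then $\alpha/(2k)\in[K/2,K]$, and $\alpha/(2k)\to K$ as $\lambda\to\infty$.

Write $u=\nabla^\perp\phi_{\rm ph}$ and $b=\bar be_1+\nabla^\perp\psi_{\rm ph}$, with $\nabla^\perp=(-\partial_2,\partial_1)$. Rescale by

$$x=k\lambda x_1,\quad y=\lambda x_2,\quad t=k\Omega t_{\rm ph},\qquad b_*^2=\Omega(k\lambda)^{2\beta-2},\quad\vartheta=k\Omega\lambda^{-2\beta},$$

$$\phi_{\rm ph}=\Omega\lambda^{-2}\phi,\qquad \bar b=b_*B(t),\qquad\psi_{\rm ph}=\vartheta b_*\lambda^{-1}\Psi .$$

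Since $k\lambda$ is an integer, functions on $\mathbb T\times\mathbb T_\lambda$ define functions on $\mathbb T^2$. Let $\Delta_k=k^2\partial_x^2+\partial_y^2$, $\omega=\Delta_k\phi$ and $\{f,h\}=f_xh_y-f_yh_x$. Let $\mathcal D_k$ have symbol $d(kj,\xi)$, where $j$ is dual to $x$. With $f_u=0$ and $f_b=(d\bar b/dt_{\rm ph})e_1$, system (1.1) becomes

$$
\begin{aligned}
\omega_t+\{\phi,\omega\}&=k^{2\beta-1}\big(B\partial_x\Delta_k\Psi+\vartheta\{\Psi,\Delta_k\Psi\}\big),\\
\vartheta(\Psi_t+\{\phi,\Psi\})+\mathcal D_k\Psi&=B\phi_x .
\end{aligned}\tag{2.2}
$$

Put $\omega=-U'-\alpha\varpi$, where $\varpi$ has zero $x$-average. At $\vartheta=0$ the linearized equation is $\mathcal L\varpi=0$, where $\gamma=B^2$ and

$$\mathcal L=D+\gamma L+qV,\quad D=\partial_t+U\partial_x,\quad L=-k^{2\beta-1}\partial_x^2\mathcal D_k^{-1},\quad V=\alpha\partial_x(-\Delta_k)^{-1}.$$

We use the same letters for the action on the first harmonic $w(t,y)e^{ix}$. There $D=\partial_t+iU$ and $Vw=\frac{i\alpha}{2k}e^{-k|\cdot|}*w$, and $L$ has symbol

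$$\ell_k(\xi)=k^{-1}\ell(\xi/k),\qquad \ell(z)=1/d(1,z).$$

The *flux* of $w$ is

$$\Gamma=2\operatorname{Re}\int_{-\infty}^1\overline{Vw}\;w\,dt .$$

We will see that a wave of amplitude $\varepsilon$ changes $g$ by approximately $\varepsilon^2\xi^2\Gamma^\sharp$.

## 3. The pulse model

Since $\beta>\frac12$, $\ell$ is integrable. For $\gamma>0$ define

$$M(\gamma)=\frac1\pi\int_{\mathbb R}\frac{\exp(-\gamma\int_z^\infty\ell)}{1+z^2}\,dz,\qquad\Theta(\gamma)=\exp\Big(-\gamma\int_{\mathbb R}\ell\Big).$$

Then $0<\Theta<M<1$, the function $M$ decreases to $0$, and $\Theta/M$ is continuous and strictly decreasing.

Write $\hat w=-i\varphi$. Formally, as $k\to0$,

$$\varphi_t-\varphi_\xi=v(t)g(\xi)\quad(\xi\ne0),\qquad v=KM(\gamma)p,\qquad s=\Theta(\gamma)p,$$

where $p=\varphi(t,0^+)$ and $s=\varphi(t,0^-)$. This motivates the following definitions; Proposition 5 supplies the rigorous link. For real signals $v,s$ vanishing for $t>1$, and $g_+=g1_{\xi>0}$, put

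$$p=g_+*v,\qquad F[g,v,s]=S-R*g_+\quad(\xi>0),$$

$$R(\xi)=\int v(t)v(t-\xi)\,dt,\qquad S(\xi)=\int v(t)s(t-\xi)\,dt .$$

Convolutions with $g_+$ use $d_\lambda\xi$.

**The profile.** Fix an even $\chi\in C_c^\infty(-\frac1{100},\frac1{100})$ with $\chi\ge0$ and $\int\chi=1$. Let $\mathbb E$ denote the average over $P\in[0.99,1.01]$ with density $\chi(P-1)$. For $G_0\in C_c^\infty(0.6,1.6)$ set

$$\Sigma(\xi)=\mathbb E\big[P^{-1}G_0(\xi/P)\big],\qquad G=(1-e^{-\xi^2})\Sigma .$$

Take $G_0$ very negative on $[0.9,1.1]$, and add a large positive bump in $(1.3,1.5)$. This arranges

$$\operatorname{supp}G\subset[0.59,1.62],\qquad G\le-2\ \text{ on }[0.97,1.03],\qquad c_G:=\frac1\pi\int\frac{G}{\xi}\,d\xi\ge2. \tag{3.1}$$

**The signals.** Let $K=\|\chi\|_{L^\infty}/M(3)$. Let $\delta\in(0,\frac14]$, let $N\ge10$ be an integer, and put $r=e^{-1/N}$. Define

$$a_0=\delta+\frac r{1+r},\qquad a_l=(-r)^l\ \ (l\ge1),\qquad v(t)=\sum_{l\ge0}a_l\chi(t+lP).$$

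Then $\int v=\delta$. The power series

$$\sum_j\tilde a_jz^j=\Big(\sum_la_lz^l\Big)^{-1}=\frac{1+rz}{a_0-(1-a_0)rz}$$

has nonnegative coefficients with sum $1/\delta$. Put $\varsigma=\Theta(2)/(KM(2))$ and

$$s_l=\varsigma a_l+\delta^2\sum_j\tilde a_jG_0\Big(\frac{l+j}N\Big),\qquad s(t)=\sum_{l\ge0}s_l\chi(t+lP).$$

Then $|s_l/a_l-\varsigma|\le8\delta\|G_0\|_{L^\infty}$, and $s_l=\varsigma a_l$ for $l\ge2N$. Fix $\delta$, independently of $N$, so small that

$$Ks_l/a_l=\Theta(\gamma_l)/M(\gamma_l)\quad\text{for some }\gamma_l\in[1,3]. \tag{3.2}$$

Note that $\gamma_l=2$ for $l\ge2N$. We abbreviate $F[g]=F[g,v,s]$; it depends on $P$.

Call $g$ *admissible* if $p/a_l\ge1$ on the support of $\chi(\cdot+lP)$, for all $l$ and $P$. For admissible $g$, define on the $l$-th pulse

$$\rho=\frac{v}{KM(\gamma_l)p}\in[0,1],\qquad\mu=\rho M(\gamma_l),\qquad\theta=\rho\,\Theta(\gamma_l).$$

Set these functions to zero between pulses. By (3.2),

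$$v=K\mu p,\qquad s=\theta p. \tag{3.3}$$

Let $E(t)=e^{t/(NP)}$. The sums $\sum_l(-r)^ll^j$ are bounded uniformly in $r$. Hence, for $t\le2$ and uniformly in $N$,

$$|\partial_t^jv|\le C_jE\quad(j\ge-3),\qquad\|v\|_{L^2(-\infty,t)}\le CN^{1/2}E(t). \tag{3.4}$$

Negative $j$ denotes primitives vanishing at $-\infty$.

**The target.** Let $X=\chi*\chi$. By the definition of $\tilde a_j$, for $\xi>0$,

$$S=\varsigma R+\delta^2\sum_{n\ge1}G_0(n/N)X(\xi-nP).$$

Therefore $\mathbb ES=\varsigma\,\mathbb ER+\delta^2\Sigma_N(\xi/N)$, where

$$\Sigma_N(z)=\sum_{n\ge1}\frac1nG_0\Big(\frac nN\Big)\int X(u)\,\chi\Big(\frac{z-u/N}{n/N}-1\Big)du .$$

These are Riemann sums supported in $[\frac12,2]$, and $\Sigma_N\to\Sigma$ in $C^\infty$. Define

$$g_*(\tau,\xi)=(1-e^{-\delta^2\xi^2\tau})\,\Sigma_N(\xi/N),\qquad0\le\tau\le\tau_*:=(\delta N)^{-2}.$$

Thus $g_*(\tau_*,N\xi)\to G(\xi)$ as $N\to\infty$.

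**Lemma 3.** *There is $\eta_1>0$ with the following property. Suppose $\|g_0-G\|_1\le\eta_1$ and $\|\langle\xi\rangle^2g_0\|_2\le Q$. Let $g=g_0+g_*(\tau)+e$ on $\xi>0$, with $e$ finitely supported. If $N$ is large, and $\lambda$ is large in terms of $N$, then the following hold with $C=C(Q)$ independent of $N$ and $\lambda$.*

*(a) $\mathbb E\,(\xi^2F[g]-\partial_\tau g_*,\,e)\le CN(\|e\|_2+\|e\|_2^2)$.*

*(b) If $\|e\|_2\le N^{-3/4}$, then $g$ is admissible and $|F[g]|\le CN$ on $(0,1]$.*

*Proof.* For the explicit smooth functions $G$ and $g_*$ we may replace $d_\lambda\xi$ by $d\xi$, since the errors vanish as $\lambda\to\infty$.

(a) We have $R=\sum_{n\in\mathbb Z}r_nX(\cdot-nP)$, where $r_0\le CN$ and

$$r_{\pm n}=(-r)^n\Big(a_0+\frac{r^2}{1-r^2}\Big)\qquad(n\ge1).$$

For $\xi>0$, the function $n\mapsto e^{-n/N}n^{-1}\chi(\xi/n-1)$ is supported where $n\sim\xi$. Its $j$-th derivative is $O(\xi^{-1-j})$, uniformly in $N$. Repeated summation by parts shows that its alternating sum over $n\ge1$ is $O(\langle\xi\rangle^{-j})$ for every $j$. Thus $\bar R=\mathbb ER$ is even and

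$$|\bar R(\xi)|\le C_jN\langle\xi\rangle^{-j},\qquad\int\bar R=\delta^2,\qquad\Big|\int\xi^2\bar R\Big|\le C .$$

The last bound holds because the moments of $v$ of order at most two are bounded, by (3.4).

Since $\partial_\tau g_*=\delta^2\xi^2(\Sigma_N(\xi/N)-g_*)$,

$$\xi^2\,\mathbb EF[g]-\partial_\tau g_*=\xi^2(\varsigma\bar R-\bar R*g_{0+})+\xi^2(\delta^2g_*-\bar R*g_*)-\xi^2\bar R*e_+ .$$

The first term has norm at most $CN$. By Taylor's formula, the second has norm at most

$$C\|\xi^2g_*''\|_2+CN\|\langle\xi\rangle^2g_*'''\|_2\le CN^{1/2}.$$

For the third, symmetrize using $\frac12(\xi^2+\xi'^2)=\xi\xi'+\frac12(\xi-\xi')^2$. As $\bar R$ is positive definite, this gives $(\xi^2\bar R*e_+,e)\ge-CN\|e\|_2^2$.

(b) On the $l$-th pulse, only the pulse $l+1$ contributes to $G*v$. By (3.1), $(G*v)/a_l\ge2r>\frac32$ there. By (3.4), the contributions of $g_0-G$, $g_*$ and $e$ to $p$ are at most

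$$C\eta_1E,\qquad C\|g_*''\|_1E\le CN^{-1}E,\qquad CN^{-1/4}E .$$

So $g$ is admissible if $\eta_1$ is small and $N$ is large. These bounds also give $|p|\le CE$ for $t\le2$. Finally, $F[g](\xi)=\int v(t)\big(s(t-\xi)-p(t+\xi)\big)dt$ and $\|v\|_{L^1}\le CN$. ∎

## 4. The linearized equation

In this section $N$ is fixed, and $U$ is smooth and odd with

$$\|U'\|_{L^\infty}\le C_0,\qquad|U'(y)-1|\le C_0\alpha\langle y\rangle^{1/4},\qquad\|q\|_{L^2}\le C_0. \tag{H}$$

Constants $C$ may depend on $N$ and $C_0$, but not on $\alpha,\lambda,\gamma$. For functions on $t\le1$ (in Section 5, on $t\le4$) put

$$\|f\|_{\sigma,\mathcal X}=\sup_te^{-\sigma t}\|f(t)\|_{\mathcal X},\qquad|f|_{\sigma,\mathcal X}=\sup_te^{-\sigma t}\|f\|_{L^2(t-1,t;\mathcal X)} .$$

We omit $\mathcal X$ when it is $L^2$.

### A right inverse

**Lemma 4.** *Let $\gamma\ge1$ be smooth, and $P$-periodic for $t\le-3N$. There are $\sigma\in[\frac1{4N},\frac1{2N}]$ and a linear right inverse $\mathcal L^{-1}$, on functions of zero $x$-average, such that $\varpi=\mathcal L^{-1}(f_1+(\gamma L)^{1/2}f_2)$ satisfies*

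$$\|\varpi\|_\sigma+|(\gamma L)^{1/2}\varpi|_\sigma\le C(|f_1|_\sigma+|f_2|_\sigma).$$

*It preserves each harmonic, reality, and evenness in $(x,y)$. The number $\sigma$ does not depend on the values of $\gamma$ for $t>-3N$. For $m\ge1$,*

$$\|\mathcal L^{-1}f\|_{\sigma,H^m}\le C(m,\alpha,\|q\|_{H^m})\|f\|_{\sigma,H^m}.$$

*Proof.* On the $j$-th harmonic, the symbol of $VL^{-1/2}$ has squared $L^2(d_\lambda\xi)$ norm at most $CK^2|j|^{2\beta-3}$. This is summable in $j$. Hence $qVL^{-1/2}$ has Hilbert–Schmidt norm at most $C$. On the first harmonic we also obtain

$$\|Vw\|_{L^\infty}\le C\|L^{1/2}w\|_{L^2}\le C\|w\|_{L^1}. \tag{4.1}$$

On each harmonic the equation is a linear ODE with bounded operator coefficients. In $L^2$ it satisfies

$$\frac d{dt}\|\varpi\|^2+\gamma\|L^{1/2}\varpi\|^2\le C\big(\|\varpi\|^2+\|f_1\|^2+\|f_2\|^2\big). \tag{4.2}$$

Let $\Phi$ be the period map of $\mathcal L$ on $[-3N-P,-3N]$. Let $\Phi_0$ be that of $D+\gamma L$; it is a contraction. By Duhamel's formula and (4.2), $\Phi-\Phi_0$ has Hilbert–Schmidt norm at most $C$.

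For $|z|>1$ put $\mathcal A(z)=(z-\Phi_0)^{-1}(\Phi-\Phi_0)$. The regularized determinant $\mathfrak d(z)=\det_2(I-\mathcal A(z))$ is holomorphic, equals $1$ at infinity, and vanishes exactly where $I-\mathcal A(z)$ is not invertible. Carleman's inequalities [14, §XI.6] state that

$$|\mathfrak d|\le e^{\|\mathcal A\|_{HS}^2/2},\qquad\|\mathfrak d\,(I-\mathcal A)^{-1}\|\le e^{(1+\|\mathcal A\|_{HS}^2)/2}.$$

So the functions $\mathfrak d$ form a normal family, and no limit is identically zero. By compactness there is $c=c(N,C_0)>0$ such that each $\mathfrak d$ satisfies $|\mathfrak d|\ge c$ on some annulus $\big||z|-e^{\sigma P}\big|\le c$, with $\sigma$ in the stated interval.

On this annulus $(z-\Phi)^{-1}=\sum_{n\in\mathbb Z}\mathcal G_nz^{-n-1}$ is bounded by $C$. Hence $\sum_n e^{-\sigma Pn}\|\mathcal G_n\|\le C$. Sampling the equation at the times $-3N+nP$ gives a recurrence $\varpi_{n+1}=\Phi\varpi_n+h_n$ for $n<0$. It is solved by

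$$\varpi_n=\sum_{n'<0}\mathcal G_{n-1-n'}h_{n'} .$$

Solve forward between these times and after $-3N$, using (4.2). This defines $\mathcal L^{-1}$, and the construction respects the symmetries.

Derivatives in $x$ commute with $\mathcal L^{-1}$. For derivatives in $y$, use Duhamel's formula from $-\infty$ for $(D+\gamma L)\varpi=f-qV\varpi$, and induct on their number. The left side generates contractions and $\sigma>0$. The operator $V$ gains a derivative, and $[\partial_y^j,U]\partial_x$ contains at most $j-1$ derivatives in $y$. This gives the $H^m$ bound. ∎

### Realizing the pulse model

**Proposition 5.** *There is $C_*=C_*(N,C_0)$ with the following property. Let $C_1,\eta>0$. Take $\alpha$ small in terms of $N,C_0,C_1,\eta$, and then $\lambda$ large. Suppose that (H) holds, $\|q\|_{H^1}\le C_1$, and $g$ is admissible. Then for each $P$ there are a function $\gamma$ as in Lemma 4 and a first-harmonic solution of $\mathcal Lw=0$ on $t\le1$, with $i\hat w$ real, such that*

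$$\|w\|_\sigma+|Vw|_{\sigma,L^\infty}\le C_*,\qquad\gamma k^{2\beta-1}\le1,\qquad\|\Gamma^\sharp-F[g]\|_2\le\eta .$$

*For each $j$, $\|\gamma\|_{C^j}$ is bounded in terms of $j,N,C_0,C_1,\eta$.*

*Proof.* We choose, in order, a small $h$, a large $Y$, a small $\alpha$ and a large $\lambda$. A quantity is called *small* if these choices make it as small as we wish, uniformly in $U$ and $P$.

*Step 1: the control.* By Cauchy–Schwarz, $|\partial_t^jp|\le C_jE$. Hence $\rho$ has bounded derivatives.

Choose $\gamma_\infty\ge3$ with $M(\gamma_\infty)\le h$. Choose a smooth $\mathcal H:[0,1]\times\mathbb R/\mathbb Z\to[0,1]$ with $\mathcal H(0,\cdot)=0$, such that each $\mathcal H(a,\cdot)$ equals $1_{[0,a]}$ outside a set of measure $h$. On the $l$-th pulse put

$$\gamma(t)=\gamma_\infty+(\gamma_l-\gamma_\infty)\,\mathcal H\big(\rho(t),n(t+lP)^2\big),$$

and put $\gamma=\gamma_\infty$ elsewhere. This function is $P$-periodic for $t\le-3N$. Also $\gamma k^{2\beta-1}\le1$ for small $\alpha$.

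Expand $M(\gamma)$ and $\Theta(\gamma)$ in Fourier series in the second argument of $\mathcal H$. The zero modes are $\mu+O(h)$ and $\theta+O(h)$. Apply van der Corput's second derivative test to the other modes. For $n=n(h)$ large, it gives

$$\Big|\int_I(M(\gamma)-\mu)e^{iyt}dt\Big|+\Big|\int_I(\Theta(\gamma)-\theta)e^{iyt}dt\Big|\le Ch \tag{4.3}$$

for all $y\in\mathbb R$ and all intervals $I$ of length at most $1$.

*Step 2: passage to the line.* Multiply $q$ by an even cutoff equal to $1$ on $|y|\le Y$ and supported in $|y|\le2Y$. Regard the result $q_Y$ as a function on $\mathbb R$, and let $g_Y=q_Y^\sharp$. Convolutions with $g_Y$ use Lebesgue measure.

For $f$ decaying at infinity and $|y|\le\pi\lambda$, summation by parts gives

$$\Big|\int_{\xi>0}f(\xi)\sin(\xi y)\,d_\lambda\xi\Big|\le C\|f'\|_{L^1(0,\infty)}|y|^{-1} .$$

Thus $q-q_Y$ contributes $O(Y^{-1/2}E)$ to $p$ and $O(Y^{-1/2})$ to $F[g]$. Consequently $(g_{Y+}*v-p)/E$ and $F[g_Y,v,s]-F[g]$ are uniformly small.

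Both $F[g_Y,v,s]$ and $F[g]$ are Lipschitz and $O(\langle\xi\rangle^{-1})$, with bounds depending on $C_1$. Their difference is therefore small in $\|\cdot\|_2$. Let $\Gamma_Y$ be the odd function on $\mathbb R$ with $\Gamma_Y^\sharp=F[g_Y,v,s]$ on $\xi>0$. By approximation in $C_c^\infty(0,\infty)$ and Poisson summation, it suffices to make $\Gamma-\Gamma_Y$ small in $L^2(-\pi\lambda,\pi\lambda)$.

For $t\le1$ define

$$\tilde v=KM(\gamma)p,\qquad\tilde p=g_{Y+}*\tilde v,\qquad\tilde s=\Theta(\gamma)\tilde p .$$

By (3.3) and (4.3), the restrictions of $\tilde v-v$ and $\Theta(\gamma)p-s$ to $(-\infty,t)$ have Fourier transforms bounded by $ChE(t)$. Plancherel's theorem shows that

$$E(t)^{-1}\|\tilde p-p\|_{L^2(-\infty,t)}\quad\text{and}\quad\|F[g_Y,\tilde v,\tilde s]-F[g_Y,v,s]\|_{L^2(0,\infty)}\quad\text{are small.} \tag{4.4}$$

*Step 3: an explicit wave.* On $\mathbb R$, solve $(\partial_t+iy+\gamma L)w_0=-\tilde vq_Y$ from $t=-\infty$. Then $\hat w_0=-i\varphi$, where

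$$\varphi(t,\xi)=\int_0^\infty\tilde v(t-a)\,g_Y(\xi+a)\exp\Big(-\int_0^a\gamma(t-a')\ell_k(\xi+a')\,da'\Big)da .$$

We have $\|\varphi(t)\|_{L^2\cap L^\infty}\le CE$, with $C$ independent of $h$ and $Y$. Time derivatives obey the same bound with a constant depending on $h$. Using $\varphi_\xi=\varphi_t+\gamma\ell_k\varphi-\tilde vg_Y$ twice and interpolating, we obtain

$$\|\langle y\rangle^aw_0\|_{L^2}\le C(h,Y)\,k^{1/2-a}E\qquad(1\le a\le2). \tag{4.5}$$

The vertical velocity is

$$v_0:=Vw_0=\frac{\alpha}{2\pi k}\int\frac{\varphi(t,kz)}{1+z^2}e^{ikzy}dz .$$

Hence $|v_0|\le CE$ and $|\partial_tv_0|\le C(h)E$. By (4.5) and the convolution formula for $V$, $v_0/E$ is small on $|y|\ge k^{-2}$.

Let $k\to0$ with $\alpha/(2k)\to K$. Then $\varphi(t,kz)\to\tilde p(t)\exp(-\gamma(t)\int_z^\infty\ell)$. Therefore

$$v_0\to KM(\gamma)\tilde p=\tilde v+KM(\gamma)(\tilde p-p)\quad\text{locally uniformly.} \tag{4.6}$$

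Moreover, in $L^2(\xi>0)$,

$$
\begin{aligned}
\varphi(t,\xi)&\to\int_0^\infty\tilde v(t-a)g_Y(\xi+a)\,da,\\
\varphi(t,-\xi)&\to\tilde s(t-\xi)-\int_0^\xi\tilde v(t-a)g_Y(\xi-a)\,da .
\end{aligned}
$$

These limits are uniform in $U$ and $P$, because for fixed $h,Y$ the data $(q_Y,p,\gamma,P)$ range over a precompact set, locally in time. Large negative times are controlled by $E$.

We have $(2\operatorname{Re}w_0)^\sharp(\xi)=\varphi(-\xi)-\varphi(\xi)$. Multiplying its limit by $\tilde v$ and integrating in time gives exactly $F[g_Y,\tilde v,\tilde s]$. By (4.4) and (4.6),

$$2\operatorname{Re}\int_{-\infty}^1\bar v_0w_0\,dt-\Gamma_Y\quad\text{is small in }L^2(\mathbb R). \tag{4.7}$$

*Step 4: correction.* Periodize $w_0$. This commutes with $L$ and $V$, and by (4.5) the translates contribute errors that vanish as $\lambda\to\infty$. Up to these errors,

$$\mathcal Lw_0=i(U-y)w_0+(v_0-\tilde v)q_Y+v_0(q-q_Y).$$

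The first term is $O(C(h,Y)k^{1/4})$ in $|\cdot|_\sigma$, by (H) and (4.5). The second is small by (4.4) and (4.6). The third is small on $|y|\ge k^{-2}$.

On $|y|\le k^{-2}$, (H) gives $|U|\ge|y|/2$. Put

$$w_1=iU^{-1}v_0(q-q_Y)1_{|y|\le k^{-2}} .$$

Then $iUw_1$ cancels the rest of the third term, and

$$\|w_1\|_{L^1\cap L^2}+\|\partial_tw_1\|_{L^2}\le C(h)Y^{-1/2}E .$$

By (4.1), $\mathcal L(w_0+w_1)=f_1+(\gamma L)^{1/2}f_2$ with $|f_1|_\sigma+|f_2|_\sigma$ small. Set

$$w=w_0+w_1-\mathcal L^{-1}\mathcal L(w_0+w_1).$$

The constant in Lemma 4 does not depend on $h,Y,\alpha,\lambda$. So $\|w-w_0\|_\sigma$ and $|V(w-w_0)|_{\sigma,L^\infty}$ are small. The proposition follows from (4.7) and the bounds on $w_0,v_0$. ∎

### No loss of derivatives

The increment $-\varepsilon^2\Gamma''$ of $q$ has two fewer derivatives than $q$. The next lemma shows that its top-order part has a good sign.

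**Lemma 6.** *In Proposition 5, assume also $\alpha\|q\|_{H^1}\le1$. For every $m\ge0$,*

$$\|w\|_{\sigma,H^m}+\|\Gamma\|_{H^m}\le K_m\|q\|_{H^m},\qquad-\langle\Gamma'',q\rangle_{H^m}\le K_m\|q\|_{H^m}^2,$$

*where $K_m$ depends only on $m,N,C_0$.*

*Proof.* Put $\mathsf v=Vw$. As in Lemma 4, $w$ is smooth. The symbol of $V$ gives

$$\|\mathsf v'\|_{L^\infty}\le C\|w\|_{L^2},\qquad\|\mathsf v''\|_{H^j}\le\alpha\|w\|_{H^j}.$$

Similarly, $U'$ is bounded and $U''=\alpha q$. The Leibniz rule and the Gagliardo–Nirenberg inequalities give

$$\big\|[\partial^j,a]f-ja'\partial^{j-1}f\big\|_{H^1}\le C_j\big(\|a''\|_{H^1}\|f\|_{H^{j-1}}+\|a''\|_{H^{j-1}}\|f\|_{H^1}\big), \tag{4.8}$$

and the left side vanishes for $j=1$. We use this with $a\in\{U,\mathsf v,\bar{\mathsf v}\}$ and $f\in\{q,w\}$.

Energy estimates for $(D+\gamma L)w=-\mathsf vq$ give $\|w\|_{\sigma,H^j}\le C_j\|q\|_{H^j}$ for $j=0,1$. In particular $\alpha\|w\|_{\sigma,H^1}\le C$. Then (4.8) gives the same bound for all $j$ by induction, and also the bound on $\Gamma$.

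Fix $j\le m$, and put $f=\partial^jq$ and $W=\partial^jw$. Write $O_1$ for any function with $|\cdot|_{\sigma,H^1}\le C_j\|q\|_{H^j}$. By (4.8),

$$
\begin{aligned}
(D+\gamma L)W&=-\mathsf vf+O_1,\\
(D+\gamma L)W'&=-\mathsf vf'-h_1,&h_1&=(j+1)(iU'W+\mathsf v'f)+O_1,\\
\partial^{j+1}(\bar{\mathsf v}w)&=\bar{\mathsf v}W'+h_2,&h_2&=(j+1)\bar{\mathsf v}'W+O_1 .
\end{aligned}
$$

The energy inequality for $W'$ now yields

$$-\langle\partial^j\Gamma'',f\rangle=\langle\partial^{j+1}\Gamma,f'\rangle\le2\operatorname{Re}\int_{-\infty}^1\big(\langle h_2,f'\rangle-\langle h_1,W'\rangle\big)dt . \tag{4.9}$$

Let $Z$ solve $DZ=\mathsf v$ from $t=-\infty$. Then $\|Z\|_{\sigma,W^{1,\infty}}\le C$. Let $\mathcal S$ be a multiplier with symbol in $C_c^\infty$, equal to $1$ on $|\xi|\le1$. We compute

$$D(W-\mathcal SW+Zf)=-\gamma L(1-\mathcal S)W+\mathcal S(\mathsf vf)-i[U,\mathcal S]W+O_1 .$$

The right side is $O_1$. Indeed, for $|\xi|\ge1$,

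$$\gamma\ell_k(\xi)|\xi|\le C\gamma k^{2\beta-1}|\xi|^{1-2\beta}\le C,$$

and $[U,\mathcal S]$ maps $L^2$ to $H^1$ with norm at most $C\|U'\|_{L^\infty}$. Hence $W=-Zf+O_1$.

Thus each of $W,h_1,h_2$ has the form $af+O_1$ with $\|a\|_{\sigma,W^{1,\infty}}\le C$. Since $f$ is real, $ff'=\frac12(f^2)'$. One integration by parts in $y$ therefore bounds every term of (4.9) by $C_j\|q\|_{H^j}^2$. ∎

## 5. One step for the full MHD system

Put $A=10+10\int|G|\,d\xi$, $c_1=1/(2\log N)$ and $c_2=4A/\log N$. From now on assume

$$c_1\alpha\le\frac{\log\Omega}{\log\lambda}\le c_2\alpha, \tag{5.1}$$

and set

$$\nu=\lfloor\alpha^{-1/2}\rfloor,\qquad\Xi=\Omega^{1/1000},\qquad J=\lceil\Omega^{1/4}\rceil,\qquad\varepsilon^2=\tau_*/J .$$

Thus $\varepsilon\sim\Xi^{-125}$. For small $\alpha$,

$$\vartheta\le\Xi^{-1000},\qquad\Omega^{10\nu}\le\lambda^{\kappa/2}. \tag{5.2}$$

Let $\Pi$ be the projection onto the frequencies $|(j,\xi)|\le\Xi$.

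A *transition* is a smooth solution of (1.1) on a compact time interval with the following properties, in the original variables.

- Near each endpoint it is a steady shear flow with $b=f_u=f_b=0$.
- Its forces are divergence-free and have space-time $C^\nu$ norm at most $\lambda^{-\kappa}$.
- It satisfies $\|\operatorname{curl}u\|_{L^\infty}\ge\Omega/2$ throughout.

**Proposition 7.** *For each small $\alpha$ there is $m=m(\alpha)\ge10$ with the following property. Let $U$ and $\Gamma$ be as in Lemma 6, with $\Pi U=U$ and $\|q\|_{H^m}\le C_2$. If $\lambda$ is large in terms of $\alpha$ and $C_2$, there is a transition of duration at most $\Omega^{-7/8}$ from the profile $U$ to an odd profile*

$$U-\alpha\varepsilon^2\Pi(\Gamma+\mathcal R),\qquad\|\mathcal R\|_{H^m}\le C(\alpha,C_2)\,\Xi^{-3}.$$

*Proof.* Constants in this proof may depend on $\alpha,m,C_2$, but not on $\lambda$. Let $\chi_1$ be a smooth step function, equal to $0$ for $t\le0$ and to $1$ for $t\ge1$. For $t\le4$ take

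$$B=\gamma^{1/2}+\Xi^3\chi_1\big(\Xi^3(t-1)\big),$$

and use $B^2$ in place of $\gamma$ in $\mathcal L$. Continue the even solution $\varpi_1=2\operatorname{Re}(iwe^{ix})$ of $\mathcal L\varpi_1=0$ up to $t=4$. Lemma 6 and energy estimates give

$$\|\varpi_1\|_{\sigma,H^m}^2+\int_1^4B^2\|L^{1/2}\varpi_1\|_{H^m}^2dt\le C. \tag{5.3}$$

*Step 1: a truncated system.* Write $\langle f\rangle_x$ for the $x$-average and $f_{\neq}=f-\langle f\rangle_x$. Let $\tilde\phi$ be the perturbation of the stream function, and write

$$\Delta_k\tilde\phi=-\partial_y\bar u(t,y)-\alpha\varpi,\qquad\Psi=B\mathcal D_k^{-1}V\varpi+\Psi_1 .$$

Then (2.2) becomes

$$
\begin{aligned}
\mathcal L\varpi&=\mathcal N_1:=\alpha^{-1}\Big(\{\tilde\phi,\Delta_k\tilde\phi\}-k^{2\beta-1}\big(\vartheta\{\Psi,\Delta_k\Psi\}+B\partial_x\Delta_k\Psi_1\big)\Big)_{\neq},\\
\partial_t\bar u&=\mathcal N_2:=-\alpha\langle\varpi V\varpi\rangle_x-k^{2\beta-1}\vartheta\langle\Psi_x\Delta_k\Psi\rangle_x,\\
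(D+\vartheta^{-1}\mathcal D_k)\Psi_1&=\mathcal N_3:=-D(B\mathcal D_k^{-1}V\varpi)-\{\tilde\phi,\Psi\}.
\end{aligned}
$$

We solve this system with $\mathcal N_i$ replaced by $\Pi\mathcal N_i$. In this step $\|\cdot\|$ denotes $\|\cdot\|_{\sigma,H^m}$.

Take real right sides $f_1$ (even, of zero $x$-average), $f_2(t,y)$ (odd) and $f_3$ (odd). Put $\varpi=\varepsilon\varpi_1+\mathcal L^{-1}f_1$, and solve the other two equations from $t=-\infty$. Since $\mathcal D_k\ge c>0$ on nonzero harmonics,

$$\|\varpi-\varepsilon\varpi_1\|\le C\|f_1\|,\qquad\|\bar u\|\le C\|f_2\|,\qquad\|\Psi_1\|+\vartheta^{-1}\|\Psi_{1\neq}\|\le C\|f_3\| .$$

The commutator $[U,\mathcal D_k^{-1}V]\partial_x$ is bounded on $H^m$. Indeed, on the $j$-th harmonic the kernel of $\mathcal D_k^{-1}V$ has first absolute moment $O(|j|^{-2-2\beta})$, and only derivatives of $U$ enter. Using $D\varpi=f_1-B^2L\varpi-qV\varpi$, we get

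$$\|D(B\mathcal D_k^{-1}V\varpi)\|\le C\Xi^{10}(\varepsilon+\|f_1\|).$$

All other terms lose at most three derivatives. On the ball $\|f_1\|+\|f_2\|+\Xi^{-11}\|f_3\|\le\varepsilon$ we therefore have

$$\|\Pi\mathcal N_1\|+\|\Pi\mathcal N_2\|\le C\Xi^3\varepsilon^2,\qquad\Xi^{-11}\|\Pi\mathcal N_3\|\le C\Xi^{-1}\varepsilon .$$

The same estimates for differences show that $(f_i)\mapsto(\Pi\mathcal N_i)$ has Lipschitz constant $O(\Xi^{-1})$ on this ball. Its fixed point gives a smooth solution of the truncated system, with

$$\bar u(4)=-\alpha\varepsilon^2\Pi\int_{-\infty}^4\langle\varpi_1V\varpi_1\rangle_x\,dt+O_{H^m}(\Xi^3\varepsilon^3).$$

The integral over $t\le1$ is $\Gamma$. The integral over $[1,4]$ is $O(\Xi^{-3})$ by (5.3), because $B\ge\Xi^3$ for $t\ge1+\Xi^{-3}$ and $VL^{-1/2}$ is bounded. So $U+\bar u(4)$ has the required form.

*Step 2: the wave disappears.* Here norms are in $L^2$ at a fixed time $t\ge2$. Every term of $\mathcal N_1$ and $\mathcal N_{3\neq}$ contains a factor that is linear in $\varpi$ or in $\Psi_{1\neq}$. Splitting that factor with $\Pi$ and $1-\Pi$ gives

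$$\|f_1\|\le\|\varpi\|+\Xi^{50}\big(\|\Psi_{1\neq}\|+\Xi^{-m}\big),\qquad\|f_{3\neq}\|\le\Xi^{50}\big(\|\varpi\|+\|\Psi_{1\neq}\|+\Xi^{-m}\big).$$

Also $B^2\langle L\varpi,\varpi\rangle\ge c\Xi^4\|\Pi\varpi\|^2$. By (5.2), the quantity $\mathcal E=\|\varpi\|^2+\|\Psi_{1\neq}\|^2$ satisfies

$$\mathcal E'\le-c\Xi^4\mathcal E+C\Xi^{100-2m}.$$

Hence $\varpi$, $\Psi_{1\neq}$ and $\bar u-\bar u(4)$ are $O(\Xi^{50-m})$ for $t\ge\frac52$. The truncation errors $(1-\Pi)\mathcal N_i$ are $O(\Xi^{50-m})$ at all times.

*Step 3: cutoffs and forces.* Differentiate the truncated equations in time. If $m\ge10(\nu+10)$, all space-time derivatives of order at most $\nu+10$ of the unknowns and of the $\mathcal N_i$ are $O(\lambda^{C(\nu)})$. The exponent does not depend on $m$.

Since $\Xi\ge\lambda^{c_1\alpha/1000}$, we can fix $m=m(\alpha)$ so large that, by interpolation, every $O(\Xi^{50-m})$ term above contributes $O(\lambda^{-1})$ to the $C^\nu$ norm of the physical forces. Call such terms negligible. Here an error in the vorticity equation has zero mean and is converted to a force by $\nabla^\perp\Delta^{-1}$. An error in the equation for $\psi_{\rm ph}$ is converted by $\nabla^\perp$.

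Multiply $(\varpi,\bar u,\Psi)$ by $\chi_1(t+\log^2\lambda)$. The error is negligible, because the unknowns are $O(e^{-\sigma\log^2\lambda})$ where this cutoff varies.

Then multiply $(\varpi,\bar u-\bar u(4),\Psi)$ by $1-\chi_1(t-3)$. By Step 2, the only error that is not negligible comes from $\langle\Psi\rangle_x$. On $[\frac52,4]$, up to negligible terms, $\langle\psi_{\rm ph}\rangle_x$ solves the fractional heat equation with data $O(\lambda^{-1})$. By $t=3$ it has been smoothed for a physical time at least $1/(2\Omega)$. Since $2\beta>1$, cutting it off costs $O(\Omega^{10\nu}\lambda^{-1})$ in $C^\nu$.

Finally, switch $B$ on before the first cutoff and off after the second, each in unit rescaled time. A parallel uniform field does not affect a shear flow. At all times, the force $d\bar b/dt_{\rm ph}$ is $O(\Omega^{10\nu}\lambda^{\beta-1})$ in $C^\nu$.

By (5.2), the total force is at most $\lambda^{-\kappa}$. The duration is $O(\Omega^{-1}\log^2\lambda)$. The $x$-average of the vorticity at $y=0$ is $-\Omega(U'(0)+o(1))$. So the solution is a transition. ∎

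## 6. Reproducing the defect

Fix a small $\zeta_0\in(0,\frac14]$, to be specified in terms of $G$ and $\eta_1$ only. Put

$$\zeta(\xi)=\zeta_0|\xi|^{2-2\beta},\qquad Q_j=4(\|G\|_{L^2}+1)\sup_\xi\langle\xi\rangle^je^{-\zeta(\xi)/2}.$$

Call the shear flow (2.1) a *state* with parameters $(\Omega,\lambda,\alpha)$ if

$$
\begin{gathered}
\Pi U=U,\qquad U'(0)=1,\qquad[U']_0\le A,\qquad[U']_\kappa\le A\alpha,\\
\|g-G\|_1\le\eta_1,\qquad\|\langle\xi\rangle^jg\|_2\le Q_j\quad\text{for all }j\ge0 .
\end{gathered}
$$

**Proposition 8.** *There are $N$ and $\alpha_0>0$, and for each $\alpha\le\alpha_0$ a number $\lambda_0(\alpha)$, with the following property. From any state satisfying (5.1) and $\lambda\ge\lambda_0(\alpha)$, there is a transition of duration at most $\Omega^{-1/2}$ to a state with parameters $(\Omega_+,N\lambda,\alpha_+)$, where*

$$1+\alpha\le\Omega_+/\Omega\le1+A\alpha .$$

*One may take either $\alpha_+=\alpha$ or $\alpha_+=(1-\zeta_0)\alpha$.*

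*Proof.* The constants are chosen in the order $\zeta_0,N,\eta,\alpha,\lambda$.

*Step 1: creating the new defect.* We apply Proposition 7 a total of $J$ times, obtaining profiles $U_0=U,\dots,U_J$. Put $\tau_i=i\varepsilon^2$ and $e_i=g_i-g_0-g_*(\tau_i)$. We prove by induction that

$$
\begin{gathered}
\|e_i\|_2\le N^{-1}+C_3N\tau_i,\qquad\|\xi^{-2}e_i1_{\xi\le1}\|_2\le C_3N\tau_i,\\
1+\|q_i\|_{H^j}^2\le(1+Q_j^2)e^{(2K_j+1)\tau_i}\qquad(j\le m(\alpha)),
\end{gathered}\tag{6.1}
$$

with $C_3$ independent of $N$. These bounds hold for $i=0$.

Assume them for some $i<J$. Since $\tau_i\le(\delta N)^{-2}$, the first line shows that $\|e_i\|_2=O(1/N)$. It also shows that $e_i$ contributes $O(\alpha/N)$ to $[U_i']_0$ and $[U_i']_\kappa$. Hence (H) holds with a constant $C_0=C_0(N)$, which fixes the $K_j$. By Lemma 3(b), $g_i$ is admissible.

The second line bounds $\|q_i\|_{H^3}$ by a constant $C_1=C_1(N)$. So Propositions 5 and 7 apply for small $\alpha$ and large $\lambda$.

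Choose $P$ so that $(\xi^2F[g_i],e_i)$ does not exceed its average $\mathbb E$. Proposition 7 gives

$$q_{i+1}=q_i-\varepsilon^2\Pi(\Gamma+\mathcal R)'',\qquad g_{i+1}=g_i+\varepsilon^2\xi^2\big(\Pi(\Gamma+\mathcal R)\big)^\sharp .$$

By Lemma 6 and $\Pi q_i=q_i$,

$$\|q_{i+1}\|_{H^j}^2\le(1+2K_j\varepsilon^2)\|q_i\|_{H^j}^2+C(\alpha)\,\varepsilon^2(\Xi^{-1}+\varepsilon^2\Xi^4).$$

This propagates the Sobolev bounds. The low-frequency bound propagates by Lemma 3(b).

Both $\langle\xi\rangle^3\Gamma^\sharp$ and $\langle\xi\rangle^3F[g_i]$ have norm at most $C(N)$. By interpolation,

$$\big\|\xi^2\big((\Pi\Gamma)^\sharp-F[g_i]\big)\big\|_2\le C(N)(\eta^{1/3}+\Xi^{-1}).$$

Fix $\eta=\eta(N)$ small. For large $\lambda$ we then have

$$e_{i+1}=e_i+\varepsilon^2\big(\xi^2F[g_i]-\partial_\tau g_*(\tau_i)+\mathcal R_i\big),\qquad\|\mathcal R_i\|_2\le1 .$$

Lemma 3(a) and the choice of $P$ give

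$$\|e_{i+1}\|_2^2\le\|e_i\|_2^2+CN\varepsilon^2\|e_i\|_2+C(N)\varepsilon^4 .$$

This closes the induction if $C_3$ is large.

Write $o(1)$ for quantities that tend to zero as $N\to\infty$, with $\lambda$ large. From (6.1) at $i=J$,

$$
\begin{gathered}
U_J'(0)=1+\alpha(c_G+o(1)),\qquad[U_J']_0\le A+\tfrac14A\alpha,\\
N^{-\kappa}[U_J']_\kappa\le\tfrac14A\alpha,\qquad\|g_J(N\cdot)-G\|_2=o(1).
\end{gathered}\tag{6.2}
$$

The last norm uses $d_{N\lambda}\xi$.

*Step 2: smoothing by a transverse field.* We work in the original variables. The fields $u=(\mathcal U(t,x_2),0)$ and $b=(\mathcal B(t,x_2),\bar b(t))$ solve (1.1), with $f_u=0$ and $f_b=\bar b'e_2$, provided

$$\mathcal U_t=\bar b\,\partial_2\mathcal B,\qquad\mathcal B_t+\mathcal D\mathcal B=\bar b\,\partial_2\mathcal U .$$

Let $d_0=d(0,1)$, and fix $\chi_2\in C_c^\infty(0,1)$ with $\int\chi_2^2=1$. Take

$$\bar b=(\zeta_0d_0\Omega)^{1/2}(N\lambda)^{\beta-1}\chi_2(\Omega t).$$

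At a frequency $n=N\lambda\xi$ with $0<\xi\le\Xi$, write $(\hat{\mathcal U},\hat{\mathcal B})=(\mathsf u,i\mathsf b)\,\hat{\mathcal U}|_{t=0}$. In the time variable $\Omega t$,

$$\mathsf u'=-a\chi_2\mathsf b,\qquad\mathsf b'=-c\,\mathsf b+a\chi_2\mathsf u,\qquad c=d_0n^{2\beta}/\Omega,\quad a^2=c\,\zeta(\xi),$$

with initial data $(1,0)$. Thus $\mathsf u^2+\mathsf b^2\le1$. It follows that $|\mathsf b|\le Ca/c$ and $|1-\mathsf u|\le C\zeta$.

If $\zeta\ge1$, then $n\ge\lambda$, so $\zeta/c$ is arbitrarily small. The ratio $\mathsf r=c\mathsf b/(a\mathsf u)$ satisfies

$$\mathsf r'=-c(\mathsf r-\chi_2)+\zeta\chi_2\mathsf r^2,\qquad\mathsf u'=-\zeta\chi_2\mathsf r\,\mathsf u .$$

Hence $\mathsf r=\chi_2+O(\zeta/c)$ and $0<\mathsf u(1)\le e^{-\zeta/2}$. The shear flow is therefore multiplied by a real even multiplier $\mathsf m(\xi)=\mathsf u(1)$ with

$$|\mathsf m|\le\min(1,2e^{-\zeta/2}),\qquad|1-\mathsf m|\le C\zeta^{1/4}=C\zeta_0^{1/4}|\xi|^\kappa . \tag{6.3}$$

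The remaining field $\mathcal B$ is $O(\Omega^2\lambda^{\beta-1})$ in $L^2$, because $a/c\le C\Omega^{1/2}\lambda^{\beta-1}$. Let it diffuse for a time $1/\Omega$, and then cut it off in a further time $1/\Omega$. All forces in this step are $O(\Omega^{10\nu}\lambda^{\beta-1})$ in $C^\nu$.

The second bound in (6.3) also holds at intermediate times. By (6.2), the vorticity at $x_2=0$ remains $-\Omega(1+O(\alpha))$. So this step is a transition. The total duration is at most $J\Omega^{-7/8}+4/\Omega\le\Omega^{-1/2}$.

*Step 3: the new state.* Let $\Omega_+$ be the final shear rate at $x_2=0$. By (6.2) and (6.3),

$$\Omega_+/\Omega=1+\alpha\big(c_G+o(1)+O(A\zeta_0^{1/4})\big).$$

This lies in $[1+\alpha,1+A\alpha]$ if $\zeta_0$ is small and $N$ is large. Write the final flow in the form (2.1) with parameters $(\Omega_+,N\lambda,\alpha_+)$. Then $U_+'(0)=1$, the Fourier support condition persists, and

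$$[U_+']_0\le\frac{A+A\alpha/4}{1+\alpha}\le A,\qquad[U_+']_\kappa\le\tfrac14A\alpha\le A\alpha_+ .$$

Moreover,

$$g_+(\xi)=\frac{\Omega\alpha}{\Omega_+\alpha_+}\,\mathsf m(\xi)\,g_J(N\xi).$$

So (6.2) and (6.3) give $\|\langle\xi\rangle^jg_+\|_2\le Q_j$ for all $j$, and

$$\|g_+-G\|_1\le C(\zeta_0^{1/4}+\alpha)+C(\zeta_0)\,o(1)\le\eta_1 .\qquad∎$$

**Proof of Theorem 1.** Enlarge $\lambda_0(\alpha)$ so that $\lambda\ge\lambda_0(\alpha)$ and (5.1) imply $\Omega\ge\alpha^{-4}$.

For the initial flow take $\alpha$ small, $\lambda$ large and $\Omega=\lambda^{c_1\alpha}$. Let $\hat Z_0(\xi)=G(|\xi|)/|\xi|$, and define

$$U'=(1-\alpha Z_0(0))\cos(y/\lambda)+\alpha Z_0 .$$

On $\xi>0$, $g$ equals $G$ except at $\xi=1/\lambda$, where it is $O(1/\alpha)$. So this flow is a state when $\lambda$ is large.

Apply Proposition 8 repeatedly. Each application adds $\log N$ to $\log\lambda$. It adds between $c_1\alpha\log N$ and $\frac14c_2\alpha\log N$ to $\log\Omega$. While $\alpha$ is kept fixed, (5.1) therefore persists. After finitely many applications we also have

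$$\frac{\log\Omega}{\log\lambda}\le\tfrac12c_2\alpha,\qquad\lambda\ge\lambda_0\big((1-\zeta_0)\alpha\big).$$

At that point replace $\alpha$ by $(1-\zeta_0)\alpha$, which preserves (5.1), and continue.

The time spent at a given value of $\alpha$ is at most

$$\alpha^2\sum_{n\ge0}(1+\alpha)^{-n/2}\le C\alpha .$$

The values of $\alpha$ decrease geometrically, so the total time $T$ is finite. The transitions join to a smooth solution on $[0,T)$.

Along the iteration $\nu\to\infty$ and $\lambda\to\infty$. Hence every derivative of the forces tends uniformly to zero as $t\uparrow T$, and the forces extend smoothly by zero. Choosing the initial $\alpha$ small and the initial $\lambda$ large makes them small in any prescribed $C^\nu$ norm. Finally, $\|\operatorname{curl}u\|_{L^\infty}\ge\Omega/2\to\infty$. ∎

## 7. Proof of Theorem 2

Let $\beta>1$, and consider a smooth solution on a bounded time interval. Put $\omega=\operatorname{curl}u$ and $j=\operatorname{curl}b$. The energy estimate bounds $u,b$ in $L^\infty_tL^2$ and $b$ in $L^2_tH^\beta$. The equations for $\omega$ and $j$ give, with norms in $L^2$,

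$$\frac d{dt}\|(\omega,j)\|^2+c\|\nabla j\|^2\le C\|\omega\|\,\|j\|\,\|\nabla j\|+C\|(\omega,j)\| .$$

Since $j\in L^2_tL^2$, Gronwall's inequality bounds $u,b$ in $H^1$. They are therefore bounded in every $L^p$ with $p<\infty$.

The function $\xi\otimes\xi\,e^{-d(\xi)}$ lies in $W^{3,1}(\mathbb R^2)$, so its inverse Fourier transform is $O(\langle x\rangle^{-3})$. By scaling and periodization,

$$\|\nabla^2e^{-t\mathcal D}\|_{L^p\to L^\infty}\le Ct^{-(1+1/p)/\beta}.$$

This is integrable at $t=0$ for large $p$. Apply it to

$$\partial_tb+\mathcal Db=\nabla^\perp(u_2b_1-u_1b_2)+f_b .$$

We first find that $b$ is bounded in $W^{1,\infty}$. A second application gives

$$\|\nabla^2b(t)\|_{L^\infty}\le C+C\sup_{t'\le t}\|\omega(t')\|_{L^\infty}.$$

The equation $\omega_t+u\cdot\nabla\omega=b\cdot\nabla j+\operatorname{curl}f_u$ and Gronwall's inequality now bound $\|\omega\|_{L^\infty}$.

By the Beale–Kato–Majda criterion for MHD [6], a smooth solution continues as long as $\int(\|\omega\|_{L^\infty}+\|j\|_{L^\infty})\,dt<\infty$. Its proof is unaffected by smooth forces and by the nonnegative operator $\mathcal D$. ∎
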